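\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\wh}{\widehat}

\title[Kazhdan sets among multiplicative semigroups]{Kazhdan sets and essential components among multiplicative semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiplicative semigroup generated by eight pairwise coprime integers greater than $1$ is a Kazhdan set in $\Z$, is not a rigidity sequence, and is an essential component. To our knowledge, no finitely generated semigroup was known to have any of these properties. The corresponding questions for $\{2^a3^b\}$ are due to Badea and Grivaux, to Bergelson, del Junco, Lema\'nczyk and Rosenblatt, and to Erd\H{o}s; we do not settle that case. A link between Kazhdan sets and equidistribution was found by Badea and Grivaux. Equidistribution fails for these semigroups, and we replace it by a non-concentration estimate valid for every non-trivial character. Its proof uses Roth's method in a number of variables which grows with the scale.
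\end{abstract}

\maketitle

\section{Introduction}

We write $\T=\R/\Z$ and $\N=\{0,1,2,\dots\}$, and denote by $\|\theta\|$ the distance from $\theta$ to $\Z$. The Fourier coefficients of a probability measure $\sigma$ on $\T$ are $\wh\sigma(n)=\int e^{2i\pi n\theta}\,d\sigma(\theta)$, and $\sigma$ is \emph{continuous} if it has no atom. The notions below describe to what extent a set of translations can leave a vector, or a set of integers, almost unchanged.

\begin{definition}
A set $Q\subseteq\Z$ is a \emph{Kazhdan set} if, for some $\varepsilon>0$, every probability measure $\sigma$ on $\T$ with $\sup_{n\in Q}|\wh\sigma(n)-1|<\varepsilon$ has an atom at $0$. An infinite set of positive integers, listed in increasing order as $(n_k)$, is a \emph{rigidity sequence} if $\wh\sigma(n_k)\to1$ for some continuous probability measure $\sigma$.
\end{definition}

By the spectral theorem, the first notion is the usual one from the theory of Property (T) \cite{BdHV}. The second means that some weakly mixing system is rigid along $(n_k)$ \cite{BDLR,EG}.

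\begin{definition}
The \emph{Schnirelmann density} of a set $A$ of positive integers is $d(A)=\inf_{n\ge1}\#(A\cap[1,n])/n$. A set $H$ of positive integers is an \emph{essential component} if $d(A\cup(A+H))>d(A)$ whenever $0<d(A)<1$.
\end{definition}

The powers of one integer form a rigidity sequence and are not a Kazhdan set (see \cite{BG2}). Nor are they an essential component, by a theorem of Ruzsa \cite{Ru1}. For two generators the following questions have been raised.

\begin{question}\label{Q1}
Consider the Furstenberg set $\{2^a3^b\,;\,a,b\ge0\}$.
\begin{enumerate}
\item[(a)] (Badea and Grivaux \cite[Sec.~2]{BG2}) Is it a Kazhdan set?
\item[(b)] (Bergelson, del Junco, Lema\'nczyk and Rosenblatt \cite{BDLR}) Is it a rigidity sequence?
\item[(c)] (Erd\H{o}s, see \cite{Ru2}) Is it an essential component?
\end{enumerate}
\end{question}

The standard ways of showing that a set is Kazhdan fail here, and they fail for any finite number of generators. One way is to write every integer as a bounded sum of elements of $\pm Q$. This is impossible for a finitely generated semigroup, by a theorem of Jarden and Narkiewicz \cite{JN}. The other is the criterion of Badea and Grivaux \cite{BG1}: a generating set is Kazhdan as soon as the averages of $e^{2i\pi n\theta}$ along it tend to $0$ for all $\theta$ outside a countable set. But the same authors, in disproving a conjecture of Lyons, showed that every finitely generated semigroup $\Sigma$ admits a continuous $\sigma$ with $\inf_{h\in\Sigma}|\wh\sigma(h)|>0$ \cite[Th.~2.1]{BG2}. This rules out such equidistribution.

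The closest result in the opposite direction is due to Burton and Juschenko \cite{BJ}. For a non-lacunary semigroup they bound $\inf_{h\in\Sigma}|\wh\sigma(h)|$ by one minus the upper entropy dimension of $\sigma$. As they point out, this leaves Question \ref{Q1}~(b) open, since a continuous measure can have dimension zero. Thus even the following weaker form of Question \ref{Q1} seems to have been open.

\begin{question}\label{Q2}
Does there exist a finitely generated multiplicative semigroup of integers which is a Kazhdan set? An infinite one which is not a rigidity sequence? One which is an essential component?
\end{question}

We answer the three parts of Question \ref{Q2} affirmatively. Our proof needs eight generators, and it does not answer Question \ref{Q1}.

\section{Main results}

Throughout the paper $g_1,\dots,g_8\ge2$ are pairwise coprime integers. We set
\[
G=g_1\cdots g_8,\qquad q(a)=g_1^{a_1}\cdots g_8^{a_8}\quad(a\in\N^8),\qquad \Sigma=\{q(a)\,;\,a\in\N^8\}.
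\]

\subsection{Kazhdan sets and essential components}
Our first theorem involves no assumption of entropy or invariance on the measure.

\begin{theorem}\label{ThK}
Let $P$ be a non-constant polynomial with integer coefficients. There exists $c>0$ such that every continuous probability measure $\sigma$ on $\T$ satisfies
\[
\liminf_{h\in\Sigma,\ h\to\infty}|\wh\sigma(P(h))|\le1-c.
\]
Every set which generates $\Z$ and contains all but finitely many elements of $P(\Sigma)$ is a Kazhdan set. In particular, $\Sigma$ is a Kazhdan set and is not a rigidity sequence.
\end{theorem}

In the additive statement, a single translation already produces the gain in density.

\begin{theorem}\label{ThE}
There exists $c>0$ with the following property. If $d(A)=\alpha\in(0,1)$, then for every $n\ge1$ there exists $h\in\Sigma$ such that
\[
\#\bigl((A\cup(A+h))\cap[1,n]\bigr)\ge\bigl(\alpha+c\,\alpha^4(1-\alpha)^4\bigr)n.
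\]
In particular, $\Sigma$ is an essential component.
\end{theorem}

\subsection{A substitute for equidistribution}
It is shown in \cite{BG1} that the Kazhdan property can be read off the averages of individual characters along the set, a countable family of characters being harmless. For this purpose the averages need not tend to $0$. It is enough that they stay uniformly away from $1$. We obtain this by averaging over the boundary of the simplex $\{q(a)\le Y\}$, that is, over
\[
F_Y=\{a\in\N^8\,;\,q(a)\le Y,\text{ and either }q(a)>Y/G\text{ or some }a_i=0\}.
\]

\begin{theorem}\label{ThN}
There exist $\delta,c,Y_0>0$ such that, for every $Y\ge Y_0$ and every $\theta\in\R$ with $\|\theta\|\ge1/Y$,
\[
\#\{a\in F_Y\,;\,\|q(a)\theta\|\ge\delta\}\ge c\,\#F_Y.
\]
\end{theorem}

Theorems \ref{ThK} and \ref{ThE} both follow from Theorem \ref{ThN}. The whole simplex cannot be used in place of its boundary, as $\theta=1/G$ shows.

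\subsection{Exceptional scales}
Each $a$ for which $\|q(a)\theta\|$ is small yields a rational approximation of $\theta$. We need to know that many distinct good approximations can rarely lie close together. Let $S$ be a finite set of primes. By an \emph{$S$-unit} we mean a positive integer whose prime factors all belong to $S$.

\begin{definition}\label{DefX}
Let $K\ge10$ be an integer. A number $L\ge1$ is \emph{$K$-exceptional} if there exist $\theta\in\R$, $S$-units $q_1,\dots,q_K$ and integers $p_1,\dots,p_K$ such that the fractions $p_j/q_j$ are pairwise distinct, and
\[
\max_j|q_j\theta-p_j|\le e^{-L},\qquad \frac{\max_jq_j}{\gcd(q_1,\dots,q_K)}\le e^{KL/10}.
\]
\end{definition}

\begin{theorem}\label{ThD}
At most $C_SK^5\log K$ of the numbers $1,2,4,8,\dots$ are $K$-exceptional, where $C_S$ depends only on $S$.
\end{theorem}

For fixed $K$, this is a statement of the type provided by the Subspace Theorem of Schmidt and Schlickewei. Bugeaud, Corvaja and Zannier \cite{BCZ} used many simultaneous approximations in a similar way. We have to sum over $K$, so the polynomial bound is essential. The general bound of Evertse and Ferretti \cite{EF} for the number of exceptional intervals is exponential in the dimension (see the discussion in \cite[Sec.~2 and 3]{Ev2}). We therefore prove Theorem \ref{ThD} directly.

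This is done in Section \ref{SecD}. Theorem \ref{ThN} is proved in Section \ref{SecN}, and Theorems \ref{ThK} and \ref{ThE} in Section \ref{SecC}. Section \ref{SecX} contains examples. The classical tools we use are stated in the appendix.

\section{Linear relations between $S$-units and exceptional scales}\label{SecD}

The auxiliary polynomial below is constructed by a law of large numbers, as in Faltings and W\"ustholz \cite{FW} and in \cite{EF}. In \cite{EF} the argument is run in an exterior power, whose dimension can be exponential in $K$. We avoid this by letting a flag degenerate until it depends on a single rational number.

\subsection{The lattice of relations}\label{SecL}
Let $L\ge100\log K$ be $K$-exceptional, with data as in Definition \ref{DefX}. Dividing the $q_j$ by their gcd and multiplying $\theta$ by it, we may suppose that this gcd is $1$. Put $n=K-1$ and
\[
\Lambda=\Bigl\{z\in\Z^K\,;\,\sum_jz_jq_j=0\Bigr\},\qquad V=\Bigl\{x\in\Q^K\,;\,\sum_jx_j=0\Bigr\}.
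\]
We identify $V$ with $\Q^n$ through the first $n$ coordinates, which we call \emph{standard}.

Let $e^{\ell_1}\le\dots\le e^{\ell_n}$ be the successive minima of $\Lambda$ for the Euclidean norm, attained at independent vectors $z^1,\dots,z^n$. Writing $\odot$ for the coordinatewise product, set $u_l=z^l\odot(q_1,\dots,q_K)$. These integer vectors form a basis of $V$. The covolume of $\Lambda$ is $(\sum q_j^2)^{1/2}$, so Minkowski's second theorem gives
\begin{equation}\label{mink}
\ell_1\ge0,\qquad \ell_1+\dots+\ell_n\le\log\max_jq_j+K\log K\le KL/9.
\end{equation}

If $z\in\Lambda$ has norm at most $e^{3L/4}$, then
\[
\Bigl|\sum_jz_jp_j\Bigr|=\Bigl|\sum_jz_j(q_j\theta-p_j)\Bigr|\le\sqrt K\,e^{-L/4}<1,
\]
so that $\sum z_jp_j=0$. Since $(p_j)$ is not proportional to $(q_j)$, it follows that $\ell_n>3L/4$. On the other hand $\ell_1\le L/4$ by \eqref{mink}. We can therefore fix $k\in\{1,\dots,n-1\}$ with
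\begin{equation}\label{gap}
\ell_k\le3L/4\quad\text{and}\quad\ell_{k+1}-\ell_k\ge L/(2K).
\end{equation}

Let $R$ be the span of $u_1,\dots,u_k$. For a suitable $I\subseteq\{1,\dots,n\}$ with $k$ elements, $R$ is defined in $V$ by equations
\[
x_t=\sum_{s\in I}\xi_{ts}x_s,\qquad t\in\{1,\dots,n\}\setminus I.
\]
The height $H(\xi)$ of a rational number is the larger of the absolute values of its numerator and denominator in lowest terms.

\begin{lemma}\label{LemH}
One of the coefficients $\xi=\xi_{ts}$ satisfies $\log H(\xi)\ge L/(2K^2)$.
\end{lemma}

The proof adapts the argument by which the exceptional subspace is determined in \cite{EF} for the forms $x_1,\dots,x_n,x_1+\dots+x_n$.

\begin{proof}
Suppose not. The orthogonal complement $R^\perp$ of $R$ in $\Q^K$ is spanned by $(1,\dots,1)$ and the vectors $f_t=e_t-\sum_{s\in I}\xi_{ts}e_s$. Clearing denominators gives a non-zero multiple $f'_t\in\Z^K$ of $f_t$ whose entries are less than $e^{L/(2K)}$ in absolute value.

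For $l\le k$, the vector $f'_t\odot z^l$ belongs to $\Lambda$, because $f'_t$ is orthogonal to $u_l$. By \eqref{gap} its norm is less than $e^{\ell_{k+1}}$, so it lies in the span of $z^1,\dots,z^k$. Hence $f_t\odot R\subseteq R$, and by linearity $y\odot R\subseteq R$ for every $y\in R^\perp$.

Now $y=(p_j/q_j)_j$ belongs to $R^\perp$, since $\sum_jz^l_jp_j=0$ for $l\le k$. Its coordinates are distinct, so every coordinate projection is a polynomial in the map $x\mapsto y\odot x$. Thus $R$ contains a vector of the canonical basis of $\Q^K$. This contradicts $R\subseteq V$.
\end{proof}

\subsection{Degeneration of the flag}
Fix $s,t,\xi$ as in Lemma \ref{LemH}. From now on $e_1,\dots,e_n$ is the canonical basis of $\Q^n$, and $U$ is the $n\times n$ matrix with columns $u_1,\dots,u_n$.

\begin{lemma}\label{LemF}
There exist indices $k^-\le k<k^+$, a matrix $U'$ and a vector $w\in\Z^n$ with the following properties:
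\begin{enumerate}
\item[--] column $k^-$ of $U'$ is $e_s+\xi e_t$, column $k^+$ is $e_t$, and the other columns are the $e_j$, $j\ne s,t$, in some order;
\item[--] there are invertible upper triangular matrices $B(\rho)$, $\rho>0$, such that
\[
\operatorname{diag}(\rho^{w_1},\dots,\rho^{w_n})\,U\,B(\rho)\longrightarrow U'\quad\text{as }\rho\to\infty.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $w_s=w_t=0$. Take the other $w_j$ pairwise distinct, positive for $j\in I\setminus\{s\}$ and negative for $j\notin I\cup\{t\}$. The weight spaces are the plane $\Pi=\Q e_s+\Q e_t$ and the lines $\Q e_j$, $j\neq s,t$.

For $x\ne0$, let $\operatorname{in}(x)$ be the non-zero component of $x$ of highest weight, and let $w(x)$ be this weight. For a subspace $W$, the span $\operatorname{in}(W)$ of the vectors $\operatorname{in}(x)$, $x\in W\setminus\{0\}$, is the graded space of $W$ for the filtration by weight. In particular it has the same dimension as $W$.

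Let $W_l$ be the span of $u_1,\dots,u_l$. Choose $x_l\in W_l$ with $\operatorname{in}(x_l)\notin\operatorname{in}(W_{l-1})$. Then $x_l\notin W_{l-1}$, and the $\operatorname{in}(x_l)$ form a basis of weight vectors. Two of them, with indices $k^-<k^+$, lie in $\Pi$. After scaling, the others are the $e_j$, $j\ne s,t$.

The space $W_k=R$ has the basis $e_{s'}+\sum_{t'\notin I}\xi_{t's'}e_{t'}$, $s'\in I$. So $\operatorname{in}(W_k)$ is spanned by $e_s+\xi e_t$ and the $e_{s'}$, $s'\in I\setminus\{s\}$. It follows that $k^-\le k<k^+$, and that $\operatorname{in}(x_{k^-})=e_s+\xi e_t$ after scaling. Replacing $x_{k^+}$ by a linear combination of $x_{k^-}$ and $x_{k^+}$, we obtain $\operatorname{in}(x_{k^+})=e_t$. It remains to define $B(\rho)$ by requiring that the columns of $UB(\rho)$ be the vectors $\rho^{-w(x_l)}x_l$.
\end{proof}

\subsection{Construction of an auxiliary polynomial}
We now begin the proof of Theorem \ref{ThD}. Put
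\[
\kappa=\#S+3,\qquad m=2000\,\kappa^3K^5,\qquad\tau=\frac{m}{10\kappa K^2}.
\]
We will show that there are no $K$-exceptional powers of two $L_1,\dots,L_m$ with
\begin{equation}\label{scales}
L_1\ge320\,mK^4(12m^3)^m\quad\text{and}\quad L_{i+1}\ge160\,m^4K\,L_i\quad(1\le i<m).
\end{equation}
By a greedy choice, this implies that the number of $K$-exceptional powers of two is $O(m\log m)$, which is the theorem.

Suppose that such $L_i$ exist. We carry out the above constructions for each of them, and add an index $i$ to the resulting objects. Put $\gamma_i=\ell_{i,k_i^+}-\ell_{i,k_i^-}$, so that $\gamma_i\ge L_i/(2K)$ by \eqref{gap}. For $j\ne s_i,t_i$, let $\tilde\ell_{ij}=\ell_{il}$, where $e_j$ is column $l$ of $U_i'$. For $j=s_i,t_i$, let $\tilde\ell_{ij}=(\ell_{i,k_i^-}+\ell_{i,k_i^+})/2$.

Set $D=20mKL_m$ and $d_i=D/L_i$. These are integers, $d_i\ge20mK$, and $d=\sum_id_i\le2D/L_1$. We consider polynomials on $V^m$ which are homogeneous of degree $d_i$ in the $i$-th block of variables. Their monomials are indexed by a set $\mathcal A$ of exponents $\alpha=(\alpha_{ij})$, with $\#\mathcal A\le K^d$.

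For real weights $\omega=(\omega_{ij})$ attached to the $mn$ variables, write
\[
\Delta_\omega(\alpha)=\sum_{i,j}(\alpha_{ij}-d_i/n)\,\omega_{ij}.
\]
Suppose that $|\omega_{ij}|\le KL_i$ and that $\alpha$ is uniformly distributed in $\mathcal A$. The blocks are independent, so by Lemma \ref{LemV} the variable $\Delta_\omega(\alpha)$ has mean $0$ and variance at most $2mKD^2$. Hence
\begin{equation}\label{cheb}
\mathbb P\bigl(|\Delta_\omega(\alpha)|>\tau D\bigr)\le 2mK/\tau^2=1/(10\kappa).
\end{equation}

For each place $v\in S\cup\{\infty\}$ and each $i$, choose $j(i,v)\in\{1,\dots,K\}$ for which $|q_{ij}|_v$ is maximal. The functions $x_{ij}$, $j\ne j(i,v)$, form a coordinate system on $V^m$, which we call the \emph{$v$-coordinates}. Let $\omega^v$ give $x_{ij}$ the weight $\log|q_{ij}|_v$. Each standard coordinate is either a $v$-coordinate or minus the sum of the $v$-coordinates of its block. So the expansion of a standard monomial in $v$-coordinates has integer coefficients, whose absolute values add up to at most $K^d$.

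\begin{lemma}\label{LemP}
There is a non-zero polynomial $\Phi$ of the above degrees, with integer coefficients whose absolute values add up to at most $K^{3d}$, such that:
\begin{enumerate}
\item[(A)] for each $v\in S\cup\{\infty\}$, all monomials of $\Phi$ in $v$-coordinates satisfy $\Delta_{\omega^v}(\alpha)\le\tau D$;
\item[(B)] all monomials of $\Phi$ in standard coordinates satisfy
\[
\Delta_{\tilde\ell}(\alpha)\le\tau D,\qquad \sum_i(\alpha_{is_i}+\alpha_{it_i})L_i\ge\frac{mD}K,\qquad \alpha_{is_i}\ge\frac{d_i}{20mK}\ \text{ for all }i.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in the second condition of (B) equals $2mD/n+\Delta_\omega(\alpha)$, where $\omega_{ij}=L_i$ for $j=s_i,t_i$ and $\omega_{ij}=0$ otherwise. Also $\tau\le m/K$. So \eqref{cheb} applies to the $\#S+1$ conditions of (A) and to the first two conditions of (B). Together they require at most $\#\mathcal A/10$ coefficients to vanish. By Lemma \ref{LemV}, the last condition requires at most $\#\mathcal A/10$ more.

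We thus have at most $\#\mathcal A/5$ linear equations in $\#\mathcal A$ unknowns, with integer coefficients bounded by $K^d$. Lemma \ref{LemS} gives a non-zero solution with entries bounded by $K^{2d}$.
\end{proof}

\begin{fact}\label{FactV}
Every monomial $y^\beta$ of $\Phi(U_1y_1,\dots,U_my_m)$ satisfies
\begin{equation}\label{level}
\Delta_\ell(\beta)\ge-(\kappa-1)\tau D.
\end{equation}
\end{fact}

\begin{proof}
Let $b$ be the coefficient of $y^\beta$, a non-zero integer, and put
\[
\mu_v=\sum_i\frac{d_i}n\sum_{j\ne j(i,v)}\log|q_{ij}|_v.
\]
The substitution replaces $x_{ij}$ by $q_{ij}\sum_lz^{l}_{ij}y_{il}$, where the $z^l_{ij}$ are integers with $|z^l_{ij}|\le e^{\ell_{il}}$. Computing in $v$-coordinates and using (A), we get
\begin{align*}
\log|b|_p&\le\mu_p+\tau D\qquad(p\in S),\\
\log|b|_\infty&\le\mu_\infty+\tau D+\sum_{i,l}\beta_{il}\ell_{il}+5d\log K.
\end{align*}
The last term accounts for the coefficients of $\Phi$ in $\infty$-coordinates, whose absolute values add up to at most $K^{4d}$, and for the $n^d$ terms in a product of $d$ linear forms.

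For each $i$, the $q_{ij}$ are $S$-units with gcd $1$. The product formula and \eqref{mink} therefore give
\[
\sum_v\mu_v=-\sum_i\frac{d_i}n\log\max_jq_{ij}\le-\sum_{i,l}\frac{d_i}n\,\ell_{il}+2d\log K.
\]
Since $\sum_{v\in S\cup\{\infty\}}\log|b|_v\ge0$, we obtain
\[
0\le\Delta_\ell(\beta)+(\kappa-2)\tau D+7d\log K.
\]
Finally $7d\log K\le\tau D$ by \eqref{scales}.
\end{proof}

\subsection{End of the proof of Theorem \ref{ThD}}
An upper triangular substitution replaces $y_{il}$ by a combination of the $y_{il'}$ with $l'\ge l$. As $\ell_{il'}\ge\ell_{il}$, Fact \ref{FactV} remains true with $U_iB_i(\rho)$ in place of $U_i$. Equivalently, it holds for the polynomial $\Phi((\rho^{-w_{ij}}x_{ij})_{i,j})$ and the matrices $\operatorname{diag}(\rho^{w_{ij}})U_iB_i(\rho)$.

After multiplication by a suitable power of $\rho$, this polynomial converges as $\rho\to\infty$ to a non-zero polynomial $\Phi'$. It is the sum of the terms of $\Phi$ for which $\sum\alpha_{ij}w_{ij}$ is minimal. The vanishing of a coefficient is preserved in the limit. So, by Lemma \ref{LemF}, all monomials of $\Phi'(U'_1y_1,\dots,U'_my_m)$ satisfy \eqref{level}.

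Fix a monomial $x^\alpha$ of $\Phi'$. It satisfies (B). Put $n_i=\alpha_{is_i}+\alpha_{it_i}$. Collect the terms of $\Phi'$ which have the same exponents as $x^\alpha$ in all the variables $x_{ij}$, $j\ne s_i,t_i$, and remove this common factor. Setting $x_{is_i}=1$ and $x_{it_i}=X_i$, we obtain a non-zero $\Psi\in\Z[X_1,\dots,X_m]$. It has degree at most $n_i$ in $X_i$, and $\|\Psi\|_1\le K^{3d}$.

Since $d_i/(20mK)\le n_i\le d_i$, condition \eqref{scales} gives $n_i/n_{i+1}\ge8m^3$. Together with Lemma \ref{LemH}, it also gives
\[
n_i\log H(\xi_i)\ge\frac D{40mK^3}>(12m^3)^m\,\frac{8D\log K}{L_1}\ge(12m^3)^m\Bigl(\sum_jn_j+\log\|\Psi\|_1\Bigr).
\]
By Theorem \ref{ThR}, there are integers $0\le r_i\le n_i/4$ such that the derivative of $\Psi$ of order $(r_1,\dots,r_m)$ does not vanish at $(\xi_1,\dots,\xi_m)$.

The substitution by $U_i'$ is $x_{is_i}=y_{i,k_i^-}$ and $x_{it_i}=\xi_iy_{i,k_i^-}+y_{i,k_i^+}$, and it only renames the other variables. Hence $\Phi'(U'_1y_1,\dots,U'_my_m)$ contains the monomial $y^\beta$ which has exponent $n_i-r_i$ at $y_{i,k_i^-}$, exponent $r_i$ at $y_{i,k_i^+}$, and the exponents of $\alpha$ elsewhere. For this monomial,
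\[
\Delta_\ell(\beta)=\Delta_{\tilde\ell}(\alpha)-\sum_i\Bigl(\frac{n_i}2-r_i\Bigr)\gamma_i\le\tau D-\frac1{8K}\sum_in_iL_i\le\tau D-\frac{mD}{8K^2}.
\]
Comparing with \eqref{level}, we get $m/(8K^2)\le\kappa\tau=m/(10K^2)$. This contradiction proves Theorem \ref{ThD}.\qed

\section{Proof of Theorem \ref{ThN}}\label{SecN}

\subsection{Notation}
Let $S$ be the set of primes dividing $G$. Put $N=\log Y$, which is always assumed to be large, and
\[
F=F_Y,\qquad E=\{a\in F\,;\,q(a)>Y/G\}.
\]
The letters $C,C_1,C_2$ denote constants depending only on $g_1,\dots,g_8$. Cubes have their sides parallel to the axes.

The set $F$ lies in $[0,2N]^8$, and it is contained in the union of the eight coordinate hyperplanes and a slab of bounded width. Consequently:
\begin{enumerate}
\item[(F1)] a cube of side $w\ge1$ contains at most $Cw^7$ points of $F$, and in particular $\#F\le CN^7$;
\item[(F2)] for $1\le w\le N$, the set $F$ is covered by at most $C(N/w)^7$ cubes of side $w$.
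\end{enumerate}
Since the $g_i$ are pairwise coprime, we also have:
\begin{enumerate}
\item[(F3)] if $q(a)/q(a')$ is a quotient of two integers of absolute value at most $e^T$, then $\max_i|a_i-a'_i|\le2T$.
\end{enumerate}

Put $c_0=(\log G)^{-7}$. Each face $\{a\in F\,;\,a_i=0\}$ has at least $c_0N^7$ points, since the other seven coordinates may be chosen freely in $[0,N/\log G]$. The same bound holds for $E$: choose seven coordinates in this way, and the last one as large as possible.

Given $\theta$, and $a\in F$ with $\|q(a)\theta\|<1/2$, let $X(a)=p/q(a)$, where $p$ is the integer nearest to $q(a)\theta$. The \emph{cell} of a rational number $X$ is the set of those $a$ for which $X(a)=X$.

\subsection{A bounded number of cells suffices}
The next proposition is the only place where Theorem \ref{ThD} is used.

\begin{proposition}\label{PropC}
For every $\varepsilon\in(0,1)$ there exist $\delta(\varepsilon)\in(0,1/G]$ and $Y(\varepsilon)$ with the following property. For every $Y\ge Y(\varepsilon)$ and every $\theta\in\R$, there is a set $\mathcal X$ of at most $C_1\varepsilon^{-2}$ rational numbers such that
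\[
\#\{a\in F\,;\,\|q(a)\theta\|<\delta(\varepsilon),\ X(a)\notin\mathcal X\}\le\varepsilon N^7.
\]
\end{proposition}

\begin{proof}
For $X=p_X/q_X$ in lowest terms, define its \emph{size} by $\lambda(X)=-\log|q_X\theta-p_X|$, which may be infinite. If $X(a)=X$, then $q_X$ divides $q(a)$ and $\|q(a)\theta\|=e^{-\lambda(X)}q(a)/q_X$. Hence
\begin{equation}\label{size}
\lambda(X)\ge-\log\|q(a)\theta\|\quad\text{and}\quad q(a)/q_X\le e^{\lambda(X)}.
\end{equation}
By (F3) and (F1), if $L\ge1$ and $\lambda(X)<2L$, the cell of $X$ has at most $CL^7$ points.

Put $\eta=1/(20\log G)$. We claim that if $K\ge40\,\#S$ and $L$ is not $K$-exceptional, then a cube of side $\eta KL$ meets the cells of fewer than $K$ rationals with size in $[L,2L)$.

Indeed, suppose that it contains points $a^1,\dots,a^K$ in the cells of distinct such rationals $X_1,\dots,X_K$. Let $b$ be the coordinatewise minimum of the $a^j$. Then $q(b)$ divides $q(a^j)$, and
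\[
q_{X_j}\le q(a^j)\le q(b)e^{KL/20}.
\]
By \eqref{size}, the $p$-part of $q(a^j)/q_{X_j}$ is at most $e^{2L}$ for each $p\in S$. So the gcd of the $q_{X_j}$ is at least $q(b)e^{-2L\#S}\ge q(b)e^{-KL/20}$. Thus $L$ is $K$-exceptional, and the claim follows.

Let $K_0\ge\max(40\,\#S,1/\eta)$ be a power of two. By Theorem \ref{ThD}, there is a power of two $L_0\ge1$ such that no power of two $L\ge L_0$ is $K_0$-exceptional. Set $\delta=\min(e^{-L_0},1/G)$. Let $L_1$ be the least power of two with $\eta K_0L_1\ge N$. For $Y$ large we have $L_1\ge L_0$.

Let $\mathcal X$ be the set of the $X(a)$ of size at least $L_1$. Their denominators are $S$-units bounded by $e^N\le e^{K_0L_1/10}$. As $L_1$ is not $K_0$-exceptional, $\#\mathcal X<K_0$.

By \eqref{size}, it remains to count the points $a$ with $L_0\le\lambda(X(a))<L_1$. For a power of two $L\in[L_0,L_1)$, let $K(L)$ be the largest power of two $K\ge K_0$ such that $\eta KL<N$ and $L$ is not $K$-exceptional. It exists, because $K_0$ has both properties. With $K=K(L)$, the claim and (F2) bound the number of points $a$ with $L\le\lambda(X(a))<2L$ by
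\[
C\Bigl(\frac N{\eta KL}\Bigr)^7\cdot K\cdot L^7\le CN^7K^{-6}.
\]

If $K(L)=K$, then either $L$ is $2K$-exceptional or $N/2\le\eta KL<N$. By Theorem \ref{ThD}, a given $K$ therefore occurs for at most $CK^5\log K$ values of $L$. The total number of points is thus at most
\begin{equation}\label{series}
CN^7\sum_{K=2^j\ge K_0}K^5\log K\cdot K^{-6}\le CK_0^{-1/2}N^7.
\end{equation}
We finish by choosing the least admissible $K_0$ for which this is at most $\varepsilon N^7$.
\end{proof}

\subsection{Points lying just outside a cell}
We must still prevent a few large cells from covering $F$. The reason they cannot is that, near one cell, every other cell is small.

\begin{lemma}\label{LemO}
Let $X$ be a rational number with $|\theta-X|\le1/Y$, and let $T\ge1$. Let $\Omega$ be a set of points $a\in F$ such that $q(a)X$ is not an integer and has denominator at most $e^T$. Then for $\varepsilon\in(0,1)$ and $Y\ge Y(\varepsilon)$,
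\[
\#\{a\in\Omega\,;\,\|q(a)\theta\|<\delta(\varepsilon)\}\le\varepsilon N^7+C_2\,\varepsilon^{-2}T^7.
\]
\end{lemma}

\begin{proof}
Let $a\in\Omega$ belong to the cell of some $X'$. The number $r(a)=q(a)X'-q(a)X$ is not zero, since $q(a)X'$ is an integer. Its denominator is at most $e^T$, and
\[
|r(a)|\le1/2+q(a)|\theta-X|\le2.
\]
If $a'\in\Omega$ lies in the same cell, then $q(a)/q(a')=r(a)/r(a')$ is a quotient of integers bounded by $2e^{2T}$. By (F3) and (F1), each cell meets $\Omega$ in at most $CT^7$ points. Now apply Proposition \ref{PropC}.
\end{proof}

\subsection{End of the proof}
Let $\|\theta\|\ge1/Y$. By (F1), it suffices to find at least $cN^7$ points $a\in F$ with $\|q(a)\theta\|\ge\delta$, where $c,\delta>0$ do not depend on $\theta$ or $Y$.

Put $\varepsilon_0=c_0/2$ and $\delta_0=\delta(\varepsilon_0)$. We may suppose that fewer than $c_0N^7/4$ points of $E$ satisfy $\|q(a)\theta\|\ge\delta_0$. By Proposition \ref{PropC} and the pigeonhole principle, there is then a rational $X$ such that at least $c_1N^7$ points $a\in E$ satisfy $\|q(a)\theta\|<\delta_0$ and $X(a)=X$. Here $c_1=c_0\varepsilon_0^2/(4C_1)$. In particular
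\[
|\theta-X|<\delta_0G/Y\le1/Y,
\]
so $X$ is not an integer.

Since the $g_i$ are pairwise coprime, the set of $a$ with $q(a)X\in\Z$ has the form $b+\N^8$, and $b\ne0$. Its intersection with $F$ has at least $c_1N^7$ points and lies in a cube of side $2(N-\log q(b))$. By (F1), there is thus a constant $\gamma\in(0,1)$, depending only on the $g_i$, such that for large $Y$
\begin{equation}\label{room}
\log q(b)\le(1-\gamma)N.
\end{equation}
Fix $\tau_0\in(0,1)$ with $C_2\varepsilon_0^{-2}(\tau_0\log G)^7\le c_0/4$. We distinguish two cases.

\medskip\noindent$\bullet$ \textbf{Case 1.} We have $b_i\le\tau_0N$ for all $i$.

\smallskip
Choose $i$ with $b_i\ge1$, and let $\Omega=\{a\in F\,;\,a_i=0\}$. For $a\in\Omega$, the number $q(a)X$ is not an integer and its denominator divides $q(b)$. Apply Lemma \ref{LemO} with $\varepsilon=\varepsilon_0$ and $T=\tau_0N\log G$. At most $3c_0N^7/4$ points of $\Omega$ satisfy $\|q(a)\theta\|<\delta_0$, so at least $c_0N^7/4$ points do not.

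\medskip\noindent$\bullet$ \textbf{Case 2.} We have $b_i>\tau_0N$ for some $i$.

\smallskip
For a constant $\tau\in(0,\tau_0]$ to be chosen, let
\[
\Omega=\{a\in E\,;\,b_i-\tau N\le a_i<b_i,\ \text{and}\ a_j\ge b_j\text{ for }j\ne i\}.
\]
For $Y$ large there are at least $\tau N/2$ choices of $a_i$. By \eqref{room}, we may choose six other coordinates freely with $0\le a_j-b_j\le\gamma N/\log G$, and then take the last one as large as possible. So $\#\Omega\ge c_2\tau N^7$, where $c_2=\frac12(\gamma/\log G)^6$.

For $a\in\Omega$, the number $q(a)X$ is not an integer and its denominator divides $g_i^{b_i-a_i}$. Apply Lemma \ref{LemO} with $\varepsilon=c_2\tau/2$ and $T=\tau N\log G$. The number of $a\in\Omega$ with $\|q(a)\theta\|\ge\delta(\varepsilon)$ is at least
\[
(c_2\tau/2-C\tau^5)N^7.
\]
This is at least $c_2\tau N^7/4$ once $\tau$ is fixed small enough.

\medskip
In both cases the constants, and the lower bound required on $Y$, are independent of $\theta$. Theorem \ref{ThN} is proved.\qed

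\section{Some consequences of Theorem \ref{ThN}}\label{SecC}

Let $\nu_Y$ be the uniform probability measure on $q(F_Y)\subseteq\Sigma\cap[1,Y]$. Theorem \ref{ThN} provides $c_*>0$ such that
\begin{equation}\label{sg}
\int(1-\cos2\pi h\theta)\,d\nu_Y(h)\ge c_*\qquad\text{whenever }Y\ge Y_0\text{ and }\|\theta\|\ge1/Y.
\end{equation}

\subsection{Proof of Theorem \ref{ThK}}
We use the following form of the main result of Badea and Grivaux. It is what allows us to consider only continuous measures.

\begin{theorem}[{\cite[Th.~6.1]{BG1}}]\label{ThBG}
A set $Q$ which generates $\Z$ is a Kazhdan set if and only if, for some $\delta<1$, every probability measure $\sigma$ on $\T$ with $\inf_{n\in Q}|\wh\sigma(n)|>\delta$ has an atom.
\end{theorem}

For a probability measure $\mu$ on $\T$, put $\psi_\mu(n)=1-\operatorname{Re}\wh\mu(n)$. Integrating \eqref{sg} gives
\[
\int\psi_\mu\,d\nu_Y\ge c_*\,\mu(\{\theta\,;\,\|\theta\|\ge1/Y\}).
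\]
The $\nu_Y$-measure of any finite set tends to $0$ as $Y\to\infty$. Hence
\begin{equation}\label{limsup}
\limsup_{h\in\Sigma,\ h\to\infty}\psi_\mu(h)\ge c_*\bigl(1-\mu(\{0\})\bigr).
\end{equation}
This already shows that $\Sigma$ itself is a Kazhdan set.

Let $r\ge1$ be the degree of $P$, and write $\prod_{k=0}^{r-1}(Z-g_1^k)=\sum_{j=0}^r\lambda_jZ^j$. Then there is an integer $u\ne0$ such that
\[
\sum_{j=0}^r\lambda_jP(g_1^jh)=uh^r\quad\text{for all }h.
\]
Let $\sigma$ be continuous, and let $\mu$ be the convolution of $\sigma$ with its image under $\theta\mapsto-\theta$. Then $\mu$ is continuous and $\psi_\mu=1-|\wh\sigma|^2$.

The image of $\mu$ under $\theta\mapsto u\theta$ has no atom at $0$. Apply \eqref{limsup} to this image and to the pairwise coprime integers $g_1^r,\dots,g_8^r$. We get $\limsup_{h\in\Sigma}\psi_\mu(uh^r)\ge c'$, where $c'>0$ does not depend on $\sigma$.

The function $\sqrt{2\psi_\mu(n)}=\|e^{2i\pi n\theta}-1\|_{L^2(\mu)}$ is even and subadditive, so
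\[
\psi_\mu(uh^r)\le\Bigl(\sum_j|\lambda_j|\Bigr)^2\max_j\psi_\mu(P(g_1^jh)).
\]
Therefore
\[
\liminf_{h\in\Sigma,\ h\to\infty}|\wh\sigma(P(h))|^2\le1-c'\Bigl(\sum_j|\lambda_j|\Bigr)^{-2}.
\]
This is the first assertion, and the second follows from Theorem \ref{ThBG}. For the last, take $P(h)=h$ and note that $1\in\Sigma$.\qed

\subsection{Proof of Theorem \ref{ThE}}
The use of exponential sums to recognise essential components goes back to Linnik and Ruzsa (see \cite{Ru1}). Here we need the uniformity in \eqref{sg}.

Put $\beta=1-\alpha$, $\varepsilon=\alpha\beta/20$ and $\eta=c_3\varepsilon^2$, where $c_3\in(0,1)$ is a small constant depending on $c_*$. Let
\[
M(h)=\#\{x\in A\,;\,x+h\le n,\ x+h\notin A\}.
\]
The cardinality to be estimated is $\#(A\cap[1,n])+M(h)$. We may suppose that $[1,n]\setminus A$ has at least $\beta n/2$ elements, since otherwise there is nothing to prove. It then suffices to find $h\in\Sigma$ such that $M(h)$ is at least a constant multiple of $\eta^2n$.

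Since $1\in A$, we have $M(1)\ge1$. We may thus suppose that $\eta^2n\ge\max(Y_0,20)$. We may also suppose that $M(h)\le\eta n$ for all $h\in\Sigma$.

Let $\varphi\in\ell^2(\Z)$ be the indicator function of $A\cap[1,n]$, and put $Y=\eta n$. For $h\in\Sigma$ with $h\le Y$,
\[
2\int_\T|\wh\varphi(\theta)|^2(1-\cos2\pi h\theta)\,d\theta=\|\varphi(\cdot+h)-\varphi\|_2^2\le2(M(h)+h)\le4\eta n.
\]
By \eqref{sg}, the integral of $|\wh\varphi|^2$ over $\{\|\theta\|\ge1/Y\}$ is at most $2\eta n/c_*$. Consequently, for every integer $k$ with $1\le k\le\eta Y$,
\begin{equation}\label{smooth}
\|\varphi(\cdot+k)-\varphi\|_2^2\le(2\pi\eta)^2n+8\eta n/c_*\le C\eta n.
\end{equation}

Let $h$ be a power of $g_1$ with $\eta Y/g_1<h\le\eta Y$. Cut $[1,n]$ into consecutive blocks of $h$ integers, leaving a remainder of at most $\varepsilon n$ points. Call a block \emph{full} if the proportion of its points lying in $A$ exceeds $1-\varepsilon$, \emph{empty} if this proportion is less than $\varepsilon$, and \emph{mixed} otherwise.

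A mixed block contains at least $\varepsilon h^2/2$ pairs of points at which $\varphi$ takes different values. Summing \eqref{smooth} over $k<h$, we see that there are at most $C\eta nh$ such pairs in all. So the mixed blocks cover at most $2C\eta n/\varepsilon$ points. This is at most $\varepsilon n$ if $c_3$ is small enough.

It follows that at most $3\varepsilon n$ points of $A\cap[1,n]$ lie outside the full blocks, and at most $3\varepsilon n$ points of $[1,n]\setminus A$ lie outside the empty blocks. Now $A$ has at least $\alpha\beta n/5>3\varepsilon n$ points in $[1,\beta n/4]$, and its complement has at least $\beta n/4>3\varepsilon n$ points in $(\beta n/4,n]$. Hence some full block precedes some empty block.

At least $(1-2\varepsilon)h$ residue classes modulo $h$ meet the first of these two blocks inside $A$ and the second outside $A$. Each such class contains a point counted by $M(h)$. Thus $M(h)\ge h/2\ge\eta^2n/(2g_1)$.\qed

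\section{Examples and applications}\label{SecX}

\begin{example}
The positive integers with no prime factor larger than $19$ form an essential component with $O((\log x)^8)$ elements up to $x$. Every translate of this set is a Kazhdan set.
\end{example}

\begin{proof}
Take the first eight primes as generators. A translate contains two consecutive integers, so it generates $\Z$. Now apply Theorem \ref{ThE}, and Theorem \ref{ThK} with $P(h)=h+v$.
\end{proof}

\begin{example}
Let $Y\ge Y_0$. For every modulus $m$ with $2\le m\le Y$, consider the random walk on $\Z/m\Z$ with steps $\pm q(a)$, $a\in F_Y$. Its second largest eigenvalue is at most $1-c_*$. Thus one explicit set of $O((\log Y)^7)$ integers gives a uniform spectral gap for all these moduli.
\end{example}

\begin{proof}
The non-trivial eigenvalues are $\int\cos(2\pi hj/m)\,d\nu_Y(h)$, $0<j<m$. Since $\|j/m\|\ge1/Y$, inequality \eqref{sg} applies.
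\end{proof}

\begin{remark}
Coprimality cannot simply be replaced by multiplicative independence. Suppose that a prime $p$ divides all the generators of a finitely generated semigroup. Then $h\theta\to0$ in $\T$ along the semigroup, for every $\theta\in\Z[1/p]$. By \cite[Th.~2.3]{BG2}, the semigroup is a rigidity sequence and is not a Kazhdan set, whatever its rank.
\end{remark}

\begin{remark}
With $r$ generators, the general term of the series in \eqref{series} becomes $K^5\log K\cdot K^{2-r}$. This is the source of the condition $r\ge8$. A smaller exponent in Theorem \ref{ThD} would reduce the number of generators, but the factor $K^{2-r}$ gives no saving when $r=2$. Question \ref{Q1} therefore requires a further idea. Note also that our constants are not effective, since Theorem \ref{ThD} bounds the number of exceptional scales and not their size.
\end{remark}

\appendix
\section{Three classical tools}

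\begin{lemma}\label{LemV}
Let $d\ge n\ge2$, and let $\alpha$ be uniformly distributed among the elements of $\N^n$ with sum $d$. If $|\omega_j|\le W$ for all $j$, then $\sum_j(\alpha_j-d/n)\omega_j$ has mean $0$ and variance at most $2d^2W^2/(n+1)$. Moreover $\mathbb P(\alpha_j<x)\le2xn/d$ for every $x\ge1$.
\end{lemma}

\begin{proof}
A count of compositions gives
\[
\mathbb E\alpha_1=\frac dn,\qquad\mathbb E\alpha_1\alpha_2=\frac{d(d-1)}{n(n+1)},\qquad\mathbb E\alpha_1(\alpha_1-1)=\frac{2d(d-1)}{n(n+1)}.
\]
So the variance equals $\frac{d(d+n)}{n(n+1)}\sum_j(\omega_j-\bar\omega)^2$, where $\bar\omega$ is the mean of the $\omega_j$. The last sum is at most $nW^2$. Finally, $\mathbb P(\alpha_j=k)$ is non-increasing in $k$, and it equals $(n-1)/(d+n-1)$ for $k=0$.
\end{proof}

The next statement is Siegel's lemma (see \cite[Lem.~2.9.1]{BoGu}).

\begin{lemma}\label{LemS}
A system of at most $M/2$ homogeneous linear equations in $M$ unknowns, with integer coefficients bounded by $B\ge1$, has a non-zero integer solution with entries bounded by $MB$.
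\end{lemma}

Finally we state Evertse's sharp form of Roth's lemma \cite[Th.~3]{Ev1}, over $\Q$ and with the parameter $\varepsilon=1/4$. We write $\|\Psi\|_1$ for the sum of the absolute values of the coefficients of $\Psi$. The heights in \cite{Ev1} are defined with Euclidean norms, and the hypothesis below implies the one used there.

\begin{theorem}[\cite{Ev1}]\label{ThR}
Let $m\ge2$, and let $n_1,\dots,n_m$ be positive integers with $n_i/n_{i+1}\ge8m^3$ for $i<m$. Let $\Psi\in\Z[X_1,\dots,X_m]$ be non-zero, of degree at most $n_i$ in $X_i$. Let $\xi_1,\dots,\xi_m\in\Q$ satisfy
\[
n_i\log H(\xi_i)>(12m^3)^m\bigl(n_1+\dots+n_m+\log\|\Psi\|_1\bigr)\quad\text{for all }i.
\]
Then there are $r_1,\dots,r_m\in\N$ with $\sum_ir_i/n_i\le1/4$ such that
\[
\partial_1^{r_1}\cdots\partial_m^{r_m}\Psi(\xi_1,\dots,\xi_m)\ne0.
\]
\end{theorem}

\end{document}
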